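\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\m}{\mathfrak m}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\ebar}{\overline{\epsilon}}
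\newcommand{\Rloc}{R^{\mathrm{loc}}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Residual automorphy over a subfield]{Automorphy of representations that are residually dihedral or residually automorphic over a subfield}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a totally real field, $p$ an odd prime, and $\rho$ a two-dimensional, totally odd, geometric $p$-adic representation of $G_F$ of weight two. Suppose that $\rhobar$ is irreducible and not induced from $F(\zeta_p)$. We show that $\rho$ is automorphic as soon as $\rhobar$ comes from a Hilbert modular form over some subfield $F_0$ of $F$. The extension $F/F_0$ is arbitrary, and the Taylor--Wiles hypothesis is not assumed. This contains the theorems of Thorne and Kalyanswamy on residually dihedral representations. It also gives base change for Hilbert modular forms of regular algebraic weight along every extension of totally real fields.
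\end{abstract}
\maketitle

\section{Introduction}

\subsection{The main theorem}

Let $F$ be a totally real field and $p$ an odd prime. The usual automorphy lifting theorems for $\rho:G_F\to\GL_2(\overline{\Q}_p)$ ask two things of the residual representation. It should stay irreducible on $G_{F(\zeta_p)}$ (the Taylor--Wiles hypothesis), and it should be automorphic over $F$.

An irreducible $\rhobar$ that fails the first condition is induced from the quadratic subfield $K$ of $F(\zeta_p)/F$. Thorne \cite{Thorne} proved that its weight two lifts are automorphic when $K$ is totally real. Kalyanswamy \cite{Kal} did so whenever $F(\zeta_p)\not\subset K(\overline\gamma\ebar)\cap K(\overline\gamma\ebar^{-1})$, where $\overline\gamma$ is the ratio of the two characters in $\rhobar|_{G_K}$. In these theorems the second condition comes for free, because $\rhobar$ has soluble image. We replace Kalyanswamy's hypothesis by its consequence $K\ne F(\zeta_p)$. More importantly, we allow insoluble images, still without assuming that $\rhobar$ is automorphic over $F$.

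\begin{theorem}\label{Main}
Let $F$ be a totally real number field and $p$ an odd prime. Suppose that a continuous representation $\rho:G_F\to\GL_2(\overline{\Q}_p)$ has the following properties.
\begin{itemize}
\item[(1)] It is ramified at only finitely many places.
\item[(2)] It is de Rham above $p$, and $\mathrm{HT}_\tau(\rho)=\{0,1\}$ for all $\tau:F\hookrightarrow\overline{\Q}_p$.
\item[(3)] It is totally odd.
\item[(4)] The reduction $\rhobar$ is irreducible and is not induced from a character of $G_{F(\zeta_p)}$.
\item[(5)] For some subfield $F_0\subset F$ there is an automorphic $\rbar:G_{F_0}\to\GL_2(\overline{\F}_p)$ such that $\rbar|_{G_F}$ is a twist of $\rhobar$. (This is automatic, with $F_0=F$, if $\rhobar$ has soluble image.)
\end{itemize}
Then $\rho$ is automorphic, and so is $\rho|_{G_{F'}}$ for every finite totally real extension $F'/F$.
\end{theorem}

The second half of (4) is vacuous unless $[F(\zeta_p):F]=2$. The representations of \cite{Thorne} and \cite{Kal} satisfy (4) and (5), so the main theorems of those papers are special cases. The Taylor--Wiles hypothesis has also been relaxed by Skinner and Wiles \cite{SW2} for ordinary $\rho$, and by Pan \cite{Pan} when $p$ splits completely in $F$. Dotto and Thorne \cite{DT} treat ordinary, residually reducible representations. Thorne \cite{Thorne2} proves a lifting theorem that starts from a congruence modulo a high power of $p$.

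The point of (5) is that $F/F_0$ need not be soluble, or even Galois. The theorem therefore yields non-soluble base change.

\begin{theorem}\label{BC}
Let $F/F_0$ be any extension of totally real number fields, and let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_2(\A_{F_0})$. Then there is a regular algebraic cuspidal automorphic representation $\Pi$ of $\GL_2(\A_F)$ with $r_\iota(\Pi)\cong r_\iota(\pi)|_{G_F}$ for all $p$ and all $\iota:\overline{\Q}_p\cong\C$.
\end{theorem}

For soluble $F/F_0$ this is due to Langlands \cite{Lan}. For $F_0=\Q$ it is due to Dieulefait \cite{Die1,Die2}, after work of Hida and Maeda \cite{HM}. Five real quadratic fields $F_0$ are considered in the recent preprint \cite{Five}.

The proof of Theorem \ref{Main} has two parts.

-- In the residually dihedral case, Taylor--Wiles primes cannot kill the dual Selmer group, so the patched deformation ring has relations. We choose the primes to make the low order terms of these relations generic (Proposition \ref{Relations}). This forces the non-dihedral locus over each local component to be irreducible (Proposition \ref{Irred}), which is all that patching needs. No Ramakrishna places are used.

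-- To pass from $F_0$ to $F$, we show that the weight two forms over $F_0$ with fixed supercuspidal types at two places are all linked by congruences (Proposition \ref{Connected}). The reason is that two orthogonal projections preserving a positive definite lattice must commute. The types keep every residual representation irreducible. So the first part, together with the standard lifting theorems, carries automorphy over $F$ across every link.

We do not obtain the full Fontaine--Mazur conjecture in weight two. Reducible $\rhobar$ and $\rhobar$ induced from $F(\zeta_p)$ are not treated, and removing (5) would amount to proving Serre's conjecture over $F$.

\subsection{Automorphy of elliptic curves}

\begin{theorem}\label{Ell}
An elliptic curve $\cE$ over a totally real field $F$ is modular in each of the following cases.
\begin{itemize}
\item[(1)] $F\cap\Q(\zeta_7)=\Q$, and $\cE$ has no $F$-rational $7$-isogeny.
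\item[(2)] For some odd $p$, the representation $\cE[p]\otimes\overline{\F}_p$ satisfies (4) of Theorem \ref{Main} and is a twist of $\cE_0[p]\otimes\overline{\F}_p$, where $\cE_0$ is an elliptic curve over a subfield of $F$ of degree at most $3$.
\item[(3)] $[\Q(j(\cE)):\Q]\le3$.
\end{itemize}
\end{theorem}

Part (1) removes the split Cartan hypothesis from \cite[Theorem 1.2]{Kal}. When $7$ is unramified in $F$ it is due to Yoshikawa \cite{Yos}.

\subsection{Acknowledgements and conventions}

Several ideas are borrowed. Connectedness arguments in deformation rings come from Skinner and Wiles, and Dotto and Thorne \cite{DT} apply them to patched rings with non-zero dual Selmer group. We use Taylor's Ihara avoidance \cite{Tay2} and the good dihedral primes of Khare and Wintenberger \cite{KW}. The plan of deducing base change from chains of congruences is that of \cite{HM,Die1}. Dieulefait and Pacetti \cite{DP} proposed a connectedness conjecture over totally real fields for this purpose. Proposition \ref{Connected} is modelled on Mazur's proof that a Hecke algebra has connected spectrum \cite[II.10.6]{Maz}. The irreducibility of the theta divisor is replaced there by the argument of Eichler and Kneser \cite{Kne} on orthogonal decompositions of lattices.

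We normalize $r_\iota(\pi)$ as in \cite{Thorne}. Thus a form $\pi$ of weight $2$ with trivial central character has $\det r_\iota(\pi)=\epsilon^{-1}$, where $\epsilon$ is the cyclotomic character. We use local-global compatibility at all finite places, as recalled in \cite[\S2]{Thorne}. We write $q_v$ for the order of the residue field $k_v$, and $a_v(\pi)$ for the eigenvalue of $T_v$. The ring $\cO$ is the ring of integers of a sufficiently large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.

An irreducible mod $p$ representation is \emph{automorphic} if it is the reduction of $r_\iota(\pi)$ for a regular algebraic cuspidal $\pi$. One may then take $\pi$ of weight $2$, by increasing the level at $p$. Irreducible totally odd representations with soluble image are automorphic, by Langlands--Tunnell \cite{Lan,Tun} and the usual congruence between weight one and higher weight.

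\section{Galois Theory}

\subsection{Global Deformation Problem}

Throughout this section $\rhobar=\Ind_{G_K}^{G_F}\overline\chi:G_F\to\GL_2(k)$ is absolutely irreducible with determinant $\ebar^{-1}$. Here $K$ is the quadratic subfield of $F(\zeta_p)/F$, and $K\neq F(\zeta_p)$. We fix a finite set $S$ of finite places, containing those above $p$. We assume that $\rhobar$ is unramified outside $S$ and trivial on $G_{F_v}$ for $v\in S$. Put $d=[F:\Q]$.

Choose a basis in which $G_K$ acts diagonally. Let $H=\diag(1,-1)$, and let $\delta$ be the character of $K/F$. Then $\ad^0\rhobar=M_0\oplus M_1$, where $M_0=kH$ and $M_1$ is spanned by the two off-diagonal matrix units $e_+,e_-$.

Let $L$ be the field cut out by $\rhobar$, and $L(p)$ its maximal pro-$p$ extension. The group $\Gamma=\Gal(L/F)$ has order prime to $p$. We fix a lift of it to a subgroup of $\Gal(L(p)/F)$. The projective image of $\rhobar$ is dihedral, so it is not cyclic and has no cyclic quotient of order greater than $2$. Hence there are $\sigma_0,\sigma_1\in\Gamma$ such that
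\[
\rhobar(\sigma_0)\text{ is scalar and }\ebar(\sigma_0)\ne1,\qquad
\rhobar(\sigma_1)\text{ is not scalar and }\ebar(\sigma_1)=1 .
\]

A \emph{Taylor--Wiles set of level $N\geq 1$} is a finite set $Q$ of places $v\notin S$ such that $q_v\equiv1\bmod p^N$ and $\rhobar(\Frob_v)$ has distinct eigenvalues. Let $R_Q$ classify the tuples $(r,(t_v)_{v\in S})$ in which
\begin{itemize}
\item $r$ is a lift of $\rhobar$ to $G_{F,S\cup Q}$ with determinant $\epsilon^{-1}$, and $r|_\Gamma$ is the entrywise Teichm\"uller lift of the monomial representation $\rhobar$;
\item $t_v=\diag(*,1)$ lifts the identity matrix.
\end{itemize}
Every deformation of $\rhobar$ has exactly one representative with this restriction to $\Gamma$. So $R_Q$ is a power series ring in $\#S$ variables over the usual deformation ring.

Let $\Rloc$ be the completed tensor product, over $v\in S$, of the local lifting rings with determinant $\epsilon^{-1}$. The lifts $t_v^{-1}r|_{G_{F_v}}t_v$ make $R_Q$ an $\Rloc$-algebra. The involution $r\mapsto\delta\cdot HrH$, $t_v\mapsto t_v$ gives compatible $\Z/2$-gradings on $\Rloc$ and $R_Q$. Superscripts $+$ and $-$ denote even and odd parts. On tangent and obstruction spaces the involution acts by conjugation by $H$, so $M_0$ gives the even part and $M_1$ the odd part.

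\subsection{Galois Cohomology}

Let $W$ be a finite-dimensional $k$-representation of $G_{F,S\cup Q}$. Write $H^i_Q(W)$ for the cohomology of the mapping fibre of $C^\bullet(G_{F,S\cup Q},W)\to\bigoplus_{v\in S}C^\bullet(G_{F_v},W)$. Define the dual Selmer group
\[
D_Q(W)=\ker\Big(H^1(G_{F,S\cup Q},W^\vee(1))\to\bigoplus_{v\in Q}H^1(F_v,W^\vee(1))\Big).
\]
Poitou--Tate duality gives
\begin{equation}\label{PT}
\ker\Big(H^2_Q(W)\to\bigoplus_{v\in Q}H^2(F_v,W)\Big)\cong D_Q(W)^\vee .
\end{equation}

Put $U=H^1(G_{F,S},M_1)$ and $m=\dim H^1(G_{F,S},M_1(1))$. At $v\in Q$ all the local cohomology of $M_1$ and $M_1(1)$ vanishes. Therefore $H^1(G_{F,S\cup Q},M_1)=U$ and $\dim H^2_Q(M_1)=m$ for every $Q$.

Let $e$ be the dimension of the space of classes in $U$ that are locally trivial at $S$. Let $\Psi_Q$ be the space of classes in $H^1(G_{F,S\cup Q},M_0)$ that are locally trivial at $S$. The element $\sigma_0$ shows that $H^0(F,\ad^0\rhobar(1))=0$, so the Greenberg--Wiles formula reads
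\begin{equation}\label{GW}
\dim\Psi_Q+e-m-\dim D_Q(M_0)=\#Q-3\#S-d .
\end{equation}

The tangent space of $R_Q$ relative to $\Rloc$ has odd part of dimension $e$ and even part of dimension $g=\dim\Psi_Q+\#S$. Choose a graded presentation
\[
R_Q=P/I,\qquad P=\Rloc[[x_1,\dots,x_e,y_1,\dots,y_g]],\qquad x_i\text{ odd},\ y_i\text{ even}.
\]
It is minimal: $P$ and $R_Q$ have the same relative tangent space.

\begin{lemma}\label{Obs}
We have $\dim(I/\m_PI)^-\le m$.
\end{lemma}

\begin{proof}
A non-zero linear form $\phi$ on $I/\m_PI$ defines a small extension $P_\phi\to R_Q$ of $\Rloc$-algebras. The local representations come with lifts to $P_\phi$. The obstruction to lifting $r$ compatibly with them is a class in $H^2_Q(\ad^0\rhobar)$. It is linear in $\phi$ and respects the involution.

Suppose that this class vanishes. Then $r$ has a lift whose restrictions to the $G_{F_v}$ are conjugate to the given ones by elements of $\ker(\GL_2(P_\phi)\to\GL_2(R_Q))$. Such conjugations do nothing, because $\rhobar|_{G_{F_v}}$ is trivial. For the same reason we may normalize the lift on $\Gamma$. So $P_\phi\to R_Q$ splits over $\Rloc$, which contradicts minimality. Thus the dual of $(I/\m_PI)^-$ embeds in $H^2_Q(M_1)$.
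\end{proof}

\subsection{Existence of Auxiliary Primes}

\begin{lemma}\label{TW}
Let $Q'$ be a Taylor--Wiles set of level $N$. Let $V$ be a finite-dimensional $k$-representation of $G_{F,S\cup Q'}$ whose simple constituents occur in $\ad^0\rhobar$, and which is generated by its $\sigma_1$-invariants. For every $q\ge\#Q'+\dim D_{Q'}(V)$ there is a Taylor--Wiles set $Q\supset Q'$ of level $N$ with $\#Q=q$ and $D_Q(V)=0$.
\end{lemma}

\begin{proof}
Let $L'$ be the field cut out by $V$, $\rhobar$ and $\epsilon\bmod p^N$. Places with Frobenius $\sigma_1$ in $\Gal(L'/F)$ are Taylor--Wiles places of level $N$. Since $D_Q(V)\subset D_{Q'}(V)$, it suffices to find such a place at which a given non-zero class $[c]\in D_{Q'}(V)$ is non-zero.

The image of $\sigma_0$ is central in $\Gal(L'/F)$, and it acts on $V^\vee(1)$ by a scalar other than $1$. So $H^1(L'/F,V^\vee(1))=0$, and $c(G_{L'})$ spans a non-zero submodule of $V^\vee(1)$. This submodule is dual to a quotient of $V$, so it contains a non-zero $\sigma_1$-invariant vector. As $\sigma_1$ acts semisimply, the submodule is not contained in $(\sigma_1-1)V^\vee(1)$. Hence $c(\tau\sigma_1)\notin(\sigma_1-1)V^\vee(1)$ for some $\tau\in G_{L'}$. Now apply the Chebotarev density theorem.
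\end{proof}

\subsection{The relations coming from the $M_1(1)$ portion}

Put
\[
n=e+\sum_{v\in S}\dim H^1(F_v,M_1)=e+4\#S+2d .
\]
Fix odd elements $z_1,\dots,z_{n-e}$ of $\Rloc$ that lift a basis of the odd part of its cotangent space. Let $z$ be the column vector $(z_1,\dots,z_{n-e},x_1,\dots,x_e)^t$. Its entries generate $P^-$ over $P^+$.

\begin{definition}
Let $B$ be an $m\times n$ matrix over $P$. Write its image over $k[[y]]=P/(\m_{\Rloc},x)$ as $B_0+B_1+B_2+\cdots$, with $B_i$ homogeneous of degree $i$. We call $B$ \emph{non-degenerate} if the following holds for all non-zero $b\in\overline k^m$ and all non-zero $\xi\in\overline k^n$ with $B_0\xi=0$: either the linear form $b^tB_1\xi$ is non-zero, or the quadratic form $b^tB_2\xi$ has rank at least $2m+1$.
\end{definition}

\begin{proposition}\label{Relations}
There are integers $q$ and $g$, with $g+e-m=q-2\#S-d$, that have the following property. For every $N$ there are a Taylor--Wiles set $Q$ of level $N$ and size $q$, a presentation $R_Q=P/I$ as above, and a non-degenerate matrix $B$, such that $\rank B_0\le n-e$ and the entries of $Bz$ lie in $I$.
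\end{proposition}

\begin{proof}
\emph{Step 1: a test deformation.} By \eqref{GW} there is a Taylor--Wiles set $Q_1$ of level $N$, of size independent of $N$, with $\dim\Psi_{Q_1}\ge2m+1+m\dim U$. Choose a presentation $R_{Q_1}=P_1/I_1$. For a subspace $\Psi\subset\Psi_{Q_1}$ put
\[
A=(k\oplus U^\vee)\otimes_k(k\oplus\Psi^\vee),\qquad J=U^\vee\otimes\Psi^\vee .
\]
Here $U^\vee$ is odd, $\Psi^\vee$ is even, and each has square zero. Note that $A^-=U^\vee\oplus J$ is an ideal of square zero, and that $\m_AJ=0$.

The tautological first order deformation, with all $t_v=1$, is a graded map $R_{Q_1}\to A/J$. It sends $\Rloc$ into $k\oplus U^\vee$, the $x_i$ into $U^\vee$, and the $y_i$ into $\Psi^\vee$. The same formulas define a map $P_1\to A$, which induces a linear map $(I_1/\m I_1)^-\to J$. By Lemma \ref{Obs}, this last map vanishes when $\Psi$ lies in the common kernel of at most $m\dim U$ linear forms on $\Psi_{Q_1}$. Fix such a $\Psi$ of dimension $2m+1$. We obtain a graded map $R_{Q_1}\to A$, and so a representation $r:G_F\to\GL_2(A)$.

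\emph{Step 2: the choice of $Q$.} For $A'=A$ or $A/J$, put
\[
W(A')=(M_0\otimes A'^+)\oplus(M_1\otimes A'^-).
\]
This is a $G_F$-module under conjugation by $r$. Let $W^0\subset W(A)$ be the submodule generated by $M_0\otimes A^+$, which is the space of $\sigma_1$-invariants. We claim that $M_1\otimes J\subset W^0$.

For $s\in G_L$ write $r(s)\equiv1+\beta(s)e_++\beta'(s)e_-+\psi(s)H \bmod J$, with $\beta(s),\beta'(s)\in U^\vee$ and $\psi(s)\in\Psi^\vee$. For $s,s'\in G_L$ and $u\in\Psi^\vee$ one computes
\[
(s-1)(uH)=-2u\,(\beta(s)e_+-\beta'(s)e_-),\qquad
(s'-1)(s-1)H=-4\psi(s')\,(\beta(s)e_++\beta'(s)e_-).
\]
Restriction to $G_L$ is injective on $H^1$, so the $\psi(s')$ span $\Psi^\vee$. A class in $U$ killed by all $\beta(s)$ is killed by all $\beta'(s)$, and conversely, because $G_F\smallsetminus G_K$ exchanges the lines $ke_\pm$. Such a class is therefore zero. So the $\beta(s)$ span $U^\vee$, and so do the $\beta'(s)$. The claim follows.

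Let $V=M_0\oplus W^0$. By d\'evissage, $\dim D_{Q_1}(V)$ is bounded in terms of $\rhobar$, $S$, $\#Q_1$ and $\dim A$, hence independently of $N$. Lemma \ref{TW} gives $Q\supset Q_1$, of a size $q$ independent of $N$, with $D_Q(M_0)=D_Q(W^0)=0$. The formula for $g$ follows from \eqref{GW}. By \eqref{PT}, and because $H^2(F_v,M_1)=0$ for $v\in Q$, the map $H^2_Q(M_1\otimes J)\to H^2_Q(W^0)$ is zero. Hence so is the map to $H^2_Q(W(A))$. The long exact sequence now gives
\begin{equation}\label{Coker}
\dim\operatorname{coker}\big(H^1_Q(W(A))\to H^1_Q(W(A/J))\big)=m\dim J .
\end{equation}

\emph{Step 3: derivations.} Choose a presentation $R_Q=P/I$ whose $x_i$ lift those of $R_{Q_1}$. Let $\alpha:P\to A$ be the resulting map. Write $\Der$ for continuous $\Rloc$-linear derivations that preserve the grading.

An element of $\Der(R_Q,A')$ is an infinitesimal variation of $(r,(t_v))$ that fixes the local lifts. It thus consists of a cocycle $c$ with values in $W(A')$ that vanishes on $\Gamma$, together with elements $X_v\in M_0\otimes A'^+$ whose coboundaries are the $c|_{G_{F_v}}$. Elements of $H^1_Q(W(A'))$ have the same description, with $X_v\in W(A')$. For $v\in S$ the representation $r|_{G_{F_v}}$ is trivial modulo $A^-$, so $G_{F_v}$ fixes $M_1\otimes A'^-$. Therefore
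\[
H^1_Q(W(A'))=\Der(R_Q,A')\oplus(M_1\otimes A'^-)^{S}.
\]
By \eqref{Coker}, the cokernel of $\Der(R_Q,A)\to\Der(R_Q,A/J)$ has dimension $m\dim J$.

Lift an element of $\Der(R_Q,A/J)$ to some $\partial\in\Der(P,A)$, and restrict $\partial$ to $I$. The result does not depend on the lift, by minimality of the presentation. This construction embeds the cokernel in $\Hom_k((I/\m_PI)^-,J)$. By Lemma \ref{Obs} the embedding is bijective, and $\dim(I/\m_PI)^-=m$.

Choose $f_1,\dots,f_m\in I^-$ lifting a basis of $(I/\m_PI)^-$, and write $f=Bz$ with $B$ a matrix over $P^+$. We have shown that \emph{every element of $J^m$ equals $\partial f$ for some $\partial\in\Der(P,A)$}.

\emph{Step 4: non-degeneracy.} The kernel of $B_0$ is the odd tangent space $U$ of $R_Q$. It contains the $e$ coordinate directions of the $x_i$, so $\rank B_0\le n-e$. The vector $\alpha(z)\in(U^\vee)^n$ is the inclusion $U\subset k^n$, and $\alpha(y)\in(\Psi^\vee)^g$ is a linear map $j:\Psi\to k^g$.

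Both $\alpha$ and any $\partial\in\Der(P,A)$ kill the ideal generated by $\m_{\Rloc}^+$ and the products of two odd elements. So $\alpha(B)$ and $\partial B$ can be computed from $B_0+B_1+\cdots$. The equation $\alpha(f)=0$ then says that $B_1(j\psi)\xi=0$ for $\psi\in\Psi$ and $\xi\in U$. Thus $\alpha(B)$ kills $U$. Since $\partial z$ has non-zero entries only in the $x$-coordinates, we get $\alpha(B)\partial z=0$ and $\partial f=(\partial B)\alpha(z)$.

Write $\partial y=c+c'$, with $c\in k^g$ and $c'\in\Hom(\Psi,k^g)$. Let $B_2(\cdot,\cdot)$ be the symmetric bilinear form attached to $B_2$. The component of $\partial f$ in $J^m$ is the bilinear map
\[
U\times\Psi\to k^m,\qquad(\xi,\psi)\mapsto B_1(c'\psi)\xi+2B_2(c,j\psi)\xi .
\]
By Step 3 every bilinear map has this form, and the same then holds over $\overline k$. Suppose that $b$ and $\xi$ are non-zero and that $b^tB_1\xi=0$. It follows that every linear form on $\Psi\otimes\overline k$ is $\psi\mapsto b^tB_2(c,j\psi)\xi$ for some $c$. So $b^tB_2\xi$ has rank at least $\dim\Psi=2m+1$.
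\end{proof}

\subsection{The non-dihedral locus}

Let $B$ be an $m\times n$ matrix over $P$, and let $Z\subset\Spec\Rloc$ be closed. Write $X(Z)$ for the set of primes of $P$ that lie over $Z$, contain the entries of $Bz$, and do not contain all the entries of $z$.

\begin{proposition}\label{Irred}
Suppose that $B$ is non-degenerate and that $\rank B_0\le e-2$. If $Z$ is irreducible, then $X(Z)$ is non-empty and irreducible, and its closure has dimension $\dim Z+g+e-m$. Its generic point lies over that of $Z$.
\end{proposition}

\begin{proof}
The last assertion follows from the dimension formula, applied to the closed subsets of $Z$. For the rest we may replace $Z$ by its normalization $\Spec C$, where $C$ is a complete normal local domain.

Let $Y$ be the normalized blow-up of $\Spec C[[x]]$ along the ideal $(z)$. The entries of $Bz$ are sections of the invertible ideal $(z)$ on $Y\times_{C[[x]]}C[[x,y]]$. Let $\widetilde X$ be their zero scheme. It is proper over $C[[x,y]]$, and $X(Z)$ is the complement in $\widetilde X$ of the exceptional divisor.

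\emph{Local structure.} Take a closed point of $\widetilde X$. Let $\Lambda$ be the completed local ring of $Y$ at its image. It is normal by excellence; let $\kappa$ be its residue field. Write $z=tz'$, where $t$ generates $(z)\Lambda$, and let $\xi\in\kappa^n$ be the reduction of $z'$. Then $\xi\ne0$ and $B_0\xi=0$. The completed local ring of $\widetilde X$ is $\Lambda'=\Lambda[[y]]/(Bz')$. Its closed fibre over $\Lambda$ is $\kappa[[y]]/(h_1,\dots,h_m)$, where $h=(B_1+B_2+\cdots)\xi$.

Let $\mathfrak j$ be the ideal of $m\times m$ minors of $\partial h/\partial y$. We claim that $V(\mathfrak j)$ has codimension at least $m+2$ in $\Spec\kappa[[y]]$. After a linear change of the $h_i$, the first $a$ of them have independent linear terms, and the others have no linear term. If $a=m$ then $\mathfrak j=(1)$. Otherwise, the tangent cone of $V(\mathfrak j)$ lies in the locus where the gradients of the leading forms of the $h_i$ are dependent. At a point of that locus, some non-trivial combination of the $m-a$ quadratic forms has its gradient in a fixed $a$-dimensional space. By non-degeneracy, each combination defines in this way a linear subspace of codimension at least $2m+1-a$. The combinations form a projective space of dimension $m-a-1$, and the claim follows.

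A minimal prime of $(h)$ has height at most $m$, so it does not contain $\mathfrak j$. By the Jacobian criterion its height is then exactly $m$. Thus $h$ is a regular sequence, and $\mathfrak j$ has grade at least $2$ on $\kappa[[y]]/(h)$. By \cite[Corollary to Theorem 22.5]{Mat}, $\Lambda'$ is flat over $\Lambda$, and the ideal $\mathfrak J$ of $m\times m$ minors of $\partial(Bz')/\partial y$ has grade at least $2$ on $\Lambda'$.

The fibres of $\Lambda\to\Lambda[[y]]$ are regular. By the Jacobian criterion, so are those of $\Lambda\to\Lambda'$ away from $V(\mathfrak J)$. Hence $\Lambda'$ is normal away from $V(\mathfrak J)$ \cite[Theorem 23.9]{Mat}, and so it is normal by Serre's criterion. By flatness, $t$ is not a zero divisor in $\Lambda'$. We conclude that $\widetilde X$ is normal, that $X(Z)$ is dense in it, and that its local rings at closed points have dimension $\dim C+e+g-m$.

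\emph{Connectedness.} It remains to show that the closed fibre of $\widetilde X$ is non-empty and connected. As a set it is the locus $B_0\xi=0$ in the closed fibre of $Y$, so it depends only on the row space of $B_0$. Let $r=\rank B_0$. We may therefore replace $B$ by $B'=B_0'+(y'_{ij})$. Here $B_0'$ is an $r\times n$ matrix over $\cO$ whose reduction has the same row space, and the $y'_{ij}$ are $rn$ new variables that replace $y$. The local analysis applies equally to $B'$.

We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}: in the spectrum of a complete local domain, the zero set of $r$ non-units stays connected when one removes a closed set of codimension at least $r+2$ in that spectrum. In $\Spec C[[x,y']]$ the set $V(z)$ has codimension at least $e\ge r+2$. So $V(B'z)\smallsetminus V(z)$ is connected, and it is non-empty. It is dense in the new $\widetilde X$, which is therefore connected. This scheme is proper over a complete local ring, so its closed fibre is non-empty and connected too.
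\end{proof}

\section{Residually Dihedral Representations}

We first record the results that we quote. A soluble extension will mean a finite tower of cyclic extensions.

\begin{lemma}\label{Sol}
Let $F$ be totally real.
\begin{itemize}
\item[(1)] There are soluble totally real extensions of $F$ that are linearly disjoint from a given finite extension and have prescribed Galois completions at finitely many finite places.
\item[(2)] Let $F'/F$ be soluble and totally real, and suppose that $\rho|_{G_{F'}}$ is irreducible. Then $\rho$ is automorphic if and only if $\rho|_{G_{F'}}$ is.
\item[(3)] Let $p$ be odd and let $\rbar:G_F\to\GL_2(\overline{\F}_p)$ be automorphic with insoluble image. Over some soluble totally real extension, $\rbar$ arises from a form of weight $2$ that is unramified away from $p$.
\end{itemize}
\end{lemma}

\begin{proof}
These are \cite[Lemma 4.1.2]{CHT}, \cite[Lemma 5.1]{Thorne} and the main theorem of \cite{SW1}.
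\end{proof}

\begin{theorem}\label{Known}
Let $F$ be totally real, and let $\rho:G_F\to\GL_2(\overline{\Q}_p)$ be continuous, totally odd and finitely ramified. Then $\rho$ is automorphic in each of the following cases.
\begin{itemize}
\item[(a)] The prime $p$ is odd, $\rho$ is de Rham with Hodge--Tate weights $\{0,1\}$, and $\rhobar$ is automorphic and irreducible on $G_{F(\zeta_p)}$.
\item[(b)] We have $p=2$, and $\rhobar$ has insoluble image and is the reduction of $r_\iota(\pi)$ for some $\pi$ of weight $2$. Both $\rho$ and $r_\iota(\pi)$ have determinant $\epsilon^{-1}$ and are crystalline above $2$ with weights $\{0,1\}$, and they are ordinary at the same places above $2$.
\item[(c)] We have $p\ge7$, $\rho$ is potentially diagonalizable above $p$ with distinct Hodge--Tate weights, and $\rhobar$ is automorphic and irreducible on $G_{F(\zeta_p)}$.
\end{itemize}
\end{theorem}

\begin{proof}
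Part (a) combines \cite{Kis1,Gee,BLGG} with \cite{KT}, which removes the last restriction at $p=5$. Part (b) is contained in \cite[Theorem 3.3.5]{Kis2}. Part (c) is \cite[Theorem 4.2.1]{BLGGT}, applied over a soluble CM extension, with the ordinary automorphic lift supplied by \cite{BLGG}.
\end{proof}

\begin{theorem}\label{Dihedral}
Suppose that $\rho$ satisfies (1)--(4) of Theorem \ref{Main}, and that $\rhobar|_{G_{F(\zeta_p)}}$ is reducible. Then $\rho$ is automorphic.
\end{theorem}

\begin{proof}
The restriction $\rhobar|_{G_{F(\zeta_p)}}$ is not scalar, since the projective image of $\rhobar$ is not cyclic. So $\rhobar=\Ind_{G_K}^{G_F}\overline\chi$, where $K\neq F(\zeta_p)$ is the quadratic subfield of $F(\zeta_p)/F$. If $K$ is totally real, the theorem is \cite[Theorem 1.2]{Thorne}. So let $K$ be a CM field. If $\rho$ is induced from $K$, the inducing character is de Rham, hence comes from an algebraic Hecke character, and $\rho$ is automorphic. We therefore assume that $\rho\not\cong\rho\otimes\delta$. Below, \emph{base change} means passing to a soluble totally real extension that is linearly disjoint from the field cut out by $\rhobar$ and $\ebar$.

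\emph{Step 1: local conditions.} After base change, the totally even finite order character $\epsilon\det\rho$ is everywhere unramified. It is then a square, since the obstruction in $H^2(F,\pm1)$ is locally trivial. Twisting and changing base again, we may assume that $d$ is even, that $\det\rho=\epsilon^{-1}$, and that at each $v|p$ the representation $\rho$ is semistable and $\rhobar$ is trivial. Each $v|p$ then splits in $K$, and $F_v\neq\Q_p$.

At such a place $\rho$ has one of three \emph{kinds}: crystalline ordinary, crystalline non-ordinary, or a non-crystalline extension of $\epsilon^{-1}$ by $1$. Let $\Sigma$ be the set of places of the third kind.

\emph{Step 2: an automorphic lift that is not induced from $K$.} Choose a CM type of $K$ as follows. Its embeddings above $v|p$ induce both places of $K$ over $v$ if $\rho$ is non-ordinary at $v$, and only one of them otherwise. Take an algebraic Hecke character of this type, and twist it so that it lifts $\overline\chi$. Its automorphic induction $\pi$ has weight $2$ and lifts $\rhobar$. After a twist of $p$-power order and a base change, $\pi$ has trivial central character and is everywhere unramified. It is ordinary exactly where $\rho$ is.

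Choose $w\nmid p$ at which $\rhobar$ is trivial. For $v\in\Sigma\cup\{w\}$ we have $a_v(\pi)\equiv1+q_v$. We make $\pi$ Steinberg at these places one at a time, as in \cite[\S\S3.1, 3.5]{Kis1}. We recall the argument, since it also works for $v|p$.

Work on the definite quaternion algebra ramified at the places already treated. Localize at $\rhobar$, and at the eigenvalues modulo $\varpi$ of the $T_u$ for the other untreated places $u|p$. As $[F(\zeta_p):F]>2$, the stabilizers have order prime to $p$, so the usual pairings on $\cO$-valued forms are perfect. By strong approximation, the degeneracy map from two copies of the spherical forms to the forms of Iwahori level at $v$ is injective modulo $\varpi$. Its composite with its adjoint has determinant $(1+q_v)^2-T_v^2$, which is not a unit. So its cokernel is non-zero and torsion-free, and there is a congruent form that is Steinberg at $v$. Then make a quadratic base change in which the treated places split and the remaining ones are inert, and continue.

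After one more base change, we have the following. The form $\pi$ lifts $\rhobar$ and has the same kind as $\rho$ at each $v|p$. It is Steinberg somewhere, so $r_\iota(\pi)$ is not induced from $K$. The set $\Sigma$ has even order. Let $S$ consist of the places above $p$ and those where $\rho$ or $\pi$ ramifies. Then $\rhobar$ is trivial at each $v\in S$, and for $v\nmid p$ inertia acts unipotently in $\rho$ and in $r_\iota(\pi)$. We are in the setting of Section 2.

\emph{Step 3: we may assume that $e\ge4\#S+2d+2$.} Choose many rational primes that split completely in $L$ and lie below no place of $S$. Let $S'$ be the set of places of $F$ above them. By the Greenberg--Wiles formula, the classes in $H^1(G_{F,S\cup S'},M_1)$ that are locally trivial at $S$ form a space of dimension at least $2\#S'-2\#S-2d$.

Let $F'$ be the compositum of $F$ with a cyclic field of degree $p$ ramified exactly at the chosen primes. Restriction to $F'$ is injective on these classes, since $M_1^{G_{F'}}=0$, and it makes them unramified above $S'$. On passing to $F'$, the numbers $\#S$ and $d$ grow by a factor of at most $p$, and the conditions of Step 2 persist. So the inequality holds over $F'$ once $S'$ is large.

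\emph{Step 4: patching.} For $v|p$, let $R_v$ be the reduced quotient of the local lifting ring defined by the closure of the lifts of the same kind as $\rho$. It is an $\cO$-flat domain of dimension $4+[F_v:\Q_p]$; see \cite[Corollary 2.5.16]{Kis1}, \cite[Proposition 2.3]{Gee} and \cite[Part II, \S3.2]{KW}.

For the other $v\in S$, choose a character $\chi_v$ of $k_v^\times$ of order $p$. Let $R_v^1$ and $R_v^\chi$ classify the lifts in which inertia has characteristic polynomial $(X-1)^2$ and $(X-\chi_v)(X-\chi_v^{-1})$ respectively. These two choices, together with the $R_v$ for $v|p$, define closed subsets $Z^1$ and $Z^\chi$ of $\Spec\Rloc$. By \cite[Proposition 3.1]{Tay2} and \cite[Lemma 3.3]{BLGHT}, they have the following properties.
\begin{itemize}
\item They have the same special fibre, and both are equidimensional of dimension $1+3\#S+d$.
\item $Z^\chi$ is irreducible.
\item Each component of $Z^1$ contains a point of characteristic $p$ that lies on no other component.
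\end{itemize}

Take $Q_N$, $P\to R_{Q_N}$ and $B^{(N)}$ from Proposition \ref{Relations}. On a subsequence the $B^{(N)}$ converge to a matrix $B$. It is non-degenerate, since that condition depends only on $B$ modulo $\m_P^3$. By Step 3, $\rank B_0\le n-e\le e-2$, so Proposition \ref{Irred} applies.

Consider $\cO$-valued forms with trivial central character on the definite quaternion algebra ramified at $\Sigma$. Take maximal level above $p$, and the usual Taylor--Wiles level at $Q_N$. At the other $v\in S$ take Iwahori level, with trivial character or with the character $\chi_v\otimes\chi_v^{-1}$. Localize at $\rhobar$ and at chosen Frobenius eigenvalues at $Q_N$. At the crystalline places above $p$, localize also at $T_v-1$ or at $T_v$, according to the kind.

The Taylor--Wiles--Kisin patching construction, applied to both systems at once as in \cite{Tay2}, makes no use of a dual Selmer group. It gives finite $P$-modules $\cM^1$ and $\cM^\chi$ with the following properties.
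\begin{itemize}
\item They are killed by the entries of $Bz$, they are supported over $Z^1$ and $Z^\chi$ respectively, and $\cM^1/\varpi\cong\cM^\chi/\varpi$.
\item Each is finite free over a power series ring $S_\infty$ over $\cO$ in $q+\#S$ variables, which acts through $P$. The variables come from the diamond operators and the $t_v$.
\item If $\mathfrak a$ is the augmentation ideal of $S_\infty$, then $\cM^1/\mathfrak a$ is the space of forms with $Q=\emptyset$. The ring $P$ acts on it through a graded surjection $P\to R_\emptyset/(t_v-1)_{v\in S}$ that kills $\mathfrak a$ and $Bz$.
\end{itemize}

Both supports are therefore equidimensional of dimension $1+q+\#S$. For a component $Z$ of $Z^1$ or $Z^\chi$, the closure of $X(Z)$ has the same dimension, namely $(1+3\#S+d)+(q-2\#S-d)$. So every component of either support that is not contained in $V(z)$ is the closure of such an $X(Z)$.

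The representations $\rho$ and $r_\iota(\pi)$ define points of $\Spec P$. Points of $V(z)$ are fixed by the involution, and neither representation is isomorphic to its twist by $\delta$. So both points lie in $X(Z^1)$. The second is in the support of $\cM^1$, which therefore contains $X(Z)$ for some component $Z$ of $Z^1$. By Proposition \ref{Irred}, applied to the closed point of $Z$, this set has points of characteristic $p$. They lie in the support of $\cM^\chi$, so that support contains $X(Z^\chi)$.

Now let $Z'$ be a component of $Z^1$ such that $X(Z')$ contains the point $\rho$. Choose $\eta\in Z'$ of characteristic $p$ that lies on no other component. There is a point of $X(\overline{\{\eta\}})$ over $\eta$. It lies in $X(Z^\chi)$, hence in the support of $\cM^\chi/\varpi\cong\cM^1/\varpi$. A component of the support of $\cM^1$ through it can only be the closure of $X(Z')$. So $\rho$ lies in the support of $\cM^1$, and hence in that of $\cM^1/\mathfrak a$. Thus $\rho$ is automorphic.
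\end{proof}

Together with Theorem \ref{Known}(a), this gives the following.

\begin{corollary}\label{Lift}
If $\rho$ satisfies (1)--(4) of Theorem \ref{Main} and $\rhobar$ is automorphic, then $\rho$ is automorphic.
\end{corollary}

\section{Congruences between Hilbert Modular Forms}

In this section $F_0$ is a totally real field of even degree. A \emph{form} is a cuspidal automorphic representation of $\GL_2(\A_{F_0})$ of weight $2$ with trivial central character. Its Hecke eigenvalues are totally real algebraic integers. Let $D/F_0$ be the totally definite quaternion algebra that is split at every finite place. Let $D^1$ be its group of elements of norm one, and let $G$ be the quotient of $D^\times$ by its centre. We write $\A^\infty$ for the finite adeles of $F_0$, and $F_v$ for its completions. By the Jacquet--Langlands correspondence, the forms are the infinite-dimensional constituents of the space of locally constant functions on $G(F_0)\backslash G(\A^\infty)$.

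\subsection{Supercuspidal types}

Let $t>5$ be a prime, and let $v$ be a place of odd residue characteristic with $q_v\equiv-1\bmod t$. Choose a character $\theta$ of order $t$ of $\F_{q_v^2}^\times/\F_{q_v}^\times$. Let $\Theta_v$ be the associated cuspidal representation of $\PGL_2(k_v)$, inflated to $\PGL_2(\cO_{F_v})$. We use three standard facts.
\begin{itemize}
\item[(i)] $\Theta_v$ is self-dual of dimension $q_v-1$. It is irreducible on $\SL_2(k_v)$, because $\theta$ has order greater than $2$ on the elements of norm one.
\item[(ii)] Its reduction modulo $t$ is irreducible. It is the space of functions on $\mathbb P^1(k_v)$ with sum zero, modulo constants.
\item[(iii)] Suppose that $\pi_v$ contains $\Theta_v$ and that $v\nmid\ell$. Then the $\ell$-adic representation of $G_{F_v}$ attached to $\pi$ is induced from the unramified quadratic extension, and inertia acts by $\theta\oplus\theta^{-1}$. If also $\ell\ne t$, its reduction is therefore irreducible, and inertia has image of order $t$ in the projective representation.
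\end{itemize}

\begin{lemma}\label{Raise}
Suppose that $t$ is unramified in $F_0$, and fix $\iota:\overline{\Q}_t\cong\C$. Let $\pi$ be a form that is unramified at $v$, has irreducible residual representation, and has $a_v(\pi)\equiv0$. Then there is a form $\pi^*$ with the same residual representation such that $\pi_v^*$ contains $\Theta_v$. It can be taken unramified at every other place where $\pi$ is. If $\pi$ contains a type $\Theta_{v'}$ at another place, then $\pi^*$ can be taken to contain it too.
\end{lemma}

\begin{proof}
Consider modulo $t$ forms on $G$ with the level of $\pi$ away from $v$, with coefficients in $\Theta_{v'}$ if it is present, and with arbitrary level at $v$. From $\pi$ we get an eigenform $f\ne0$ that is fixed by $\PGL_2(\cO_{F_v})$ and has $T_vf=0$. The translates of $f$ at the $q_v+1$ neighbours of the base vertex of the tree give an equivariant map from the functions on $\mathbb P^1(k_v)$ to the forms. This map kills the constants.

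Suppose that it also killed the functions with sum zero. Then these translates would coincide, so they would be fixed by two adjacent maximal compact subgroups, and hence by $\SL_2(F_v)$. By strong approximation $f$ would factor through the reduced norm. This contradicts the irreducibility of the residual representation.

By (ii), the residual eigenvalues of $\pi$ away from $v$ therefore occur with coefficients in the reduction of $\Theta_v$. The stabilizers have order prime to $t$, because $[F_0(\zeta_t):F_0]>2$. So these forms lift to characteristic zero, and the Deligne--Serre lemma gives $\pi^*$.
\end{proof}

\subsection{Connectedness}

Let $T$ be a non-empty finite set of finite places that generates the narrow class group of $F_0$. Let $v_1,v_2\notin T$ be distinct places with types $\Theta_{v_1},\Theta_{v_2}$ as above. Let $\cA$ be the set of forms that are unramified outside $T\cup\{v_1,v_2\}$ and contain $\Theta_{v_i}$ at $v_i$. There is no restriction at $T$.

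Call $\pi,\pi'\in\cA$ \emph{congruent} if there is a maximal ideal $\lambda$ of the ring of all algebraic integers such that $a_v(\pi)\equiv a_v(\pi')\bmod\lambda$ for \emph{all} finite $v\notin T\cup\{v_1,v_2\}$.

\begin{proposition}\label{Connected}
Any two members of $\cA$ are joined by a finite chain of congruences within $\cA$.
\end{proposition}

\begin{proof}
Suppose that $\cA=\cA'\sqcup\cA''$, that $\cA''$ is non-empty, and that no member of $\cA'$ is congruent to a member of $\cA''$. We must show that $\cA'$ is empty.

Put $G_T=\prod_{v\in T}G(F_v)$ and $K^T=\prod_{v\notin T}\PGL_2(\cO_{F_v})$. Let $\sigma=\Theta_{v_1}\otimes\Theta_{v_2}$, viewed as a complex representation of $K^T$. Fix a model of $\sigma$ over a cyclotomic field, with an invariant totally positive Hermitian form $(\ ,\ )$. Let $V$ be the space of locally constant functions
\[
f:G(F_0)\backslash G(\A^\infty)\to\sigma,\qquad f(gk)=k^{-1}f(g)\quad(k\in K^T).
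\]
Put $\langle f,f'\rangle=\int(f(g),f'(g))\,dg$, for a Haar measure that gives compact open subgroups rational volume.

By (i), no one-dimensional automorphic representation contributes to $V$. So $V$ is the orthogonal sum of non-zero Hecke eigenspaces indexed by $\cA$. Write $V=V'\oplus V''$ according to the partition of $\cA$, and let $\varepsilon$ be the projection onto $V'$. Both summands are stable under $G_T$. We first prove that they are orthogonal at each point:
\begin{equation}\label{Pointwise}
(f'(g),f''(g))=0\qquad\text{for all }f'\in V',\ f''\in V'',\ g\in G(\A^\infty).
\end{equation}

Choose a compact open subgroup $K_T\subset G_T$ that fixes $f'$ and $f''$. Choose a CM field $E\subset\C$ containing our cyclotomic field and the Hecke eigenvalues on the finite-dimensional space $V^{K_T}$. Let $\Lambda\subset V^{K_T}$ consist of the functions with values in a fixed $K^T$-stable $\cO_E$-lattice in $\sigma$. It spans $V^{K_T}$. It is a positive definite $\Z$-lattice for the form $\mathrm{Tr}_{E/\Q}\langle\ ,\ \rangle$.

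Let $\mathbb T$ be the $\cO_E$-algebra of endomorphisms of $\Lambda$ generated by the $T_v$ with $v\notin T\cup\{v_1,v_2\}$. A maximal ideal of $\mathbb T$ containing the annihilators of both $V'^{K_T}$ and $V''^{K_T}$ would give a congruence between $\cA'$ and $\cA''$. So these annihilators are comaximal, and $\varepsilon$ acts on $V^{K_T}$ as an element of $\mathbb T$. Thus $\varepsilon$ is an orthogonal projection that preserves $\Lambda$. For each double coset $x\in G(F_0)\backslash G(\A^\infty)/K_TK^T$, multiplication by the indicator function $1_x$ is another orthogonal projection that preserves $\Lambda$.

Call a non-zero vector of $\Lambda$ indecomposable if it is not the sum of two non-zero orthogonal vectors of $\Lambda$. By induction on the length, the indecomposable vectors generate $\Lambda$. An orthogonal projection that preserves $\Lambda$ must send each of them to itself or to $0$. Hence any two such projections commute. In particular $1_xf'\in V'$, so $\langle1_xf',f''\rangle=0$. The function $(f'(g),f''(g))$ is constant on $x$, and \eqref{Pointwise} follows.

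Now fix $f''\in V''$ and $g$ with $f''(g)\ne0$, and let $f'\in V'$ be arbitrary. Applying \eqref{Pointwise} to the translates of $f'$ shows that $f'(gh)$ is orthogonal to $f''(g)$ for all $h\in G_T$. By strong approximation, $D^1(F_0)\prod_{v\in T}D^1(F_v)$ is dense in $D^1(A^\infty)$. So the same holds for all $h\in D^1(\A^\infty)$.

By (i), the span of the vectors $f'(gh)$ with $h\in D^1(\A^\infty)$ is either $0$ or $\sigma$, since it is stable under $\SL_2(k_{v_1})\times\SL_2(k_{v_2})$. It is orthogonal to $f''(g)$, so it is $0$. Thus every element of $V'$ vanishes on $gD^1(\A^\infty)$, and hence on $G(F_0)\,g\,D^1(\A^\infty)\,G_TK^T$. Since $T$ generates the narrow class group, reduced norms show that this set is all of $G(\A^\infty)$. So $V'=0$.
\end{proof}

\section{The Main Theorem}

Let $F/F_0$ be a finite extension of totally real fields. Say that a representation $\pi$ of weight $2$ over $F_0$ \emph{ascends} if $r_\iota(\pi)|_{G_F}$ is automorphic. This is a condition on Satake parameters, so it depends neither on the prime nor on $\iota$.

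\begin{proposition}\label{Ascend}
Suppose that $F_0$ has even degree. Let $\pi$ be a form in the sense of Section 4, without complex multiplication and unramified above $2$. Then $\pi$ ascends.
\end{proposition}

\begin{proof}
\emph{Step 1: one form that ascends.} The mod $3$ representation of the elliptic curve $X_0(11)$ has image $\GL_2(\F_3)$. This group is generated by the conjugates of $\diag(1,-1)$, so the image is the same over every totally real field. The group is soluble, so the curve is modular over $F_0$ and over $F$ by Corollary \ref{Lift}. This gives a form $\pi'$ over $F_0$ that ascends, has no complex multiplication, and is unramified above $2$.

Choose $T$ as in Section 4, containing the places where $\pi$ or $\pi'$ ramifies and no place above $2$. Choose a finite Galois extension $M/F_0$ that contains
\begin{itemize}
\item the field $F$;
\item $\zeta_\ell$, for every prime $\ell\le2[F:\Q]+1$;
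\item every quadratic extension of $F_0$ that is unramified outside $T$, $2$ and $\infty$.
\end{itemize}

\emph{Step 2: adding two types.} By \cite[Proposition 3.8]{Dim}, the residual representations of a form without complex multiplication have image containing a conjugate of $\SL_2(\F_t)$, for all but finitely many residue characteristics $t$. Choose such a prime $t=t_1>\max(5,[M:\Q])$ for both $\pi$ and $\pi'$. Take it unramified in $M$ and split completely in both Hecke fields, and fix $\iota:\overline{\Q}_t\cong\C$. Both residual representations then have image $\GL_2(\F_t)$.

Let $L/F_0$ be cut out by the two projective representations and $\ebar$. The group $\Gal(L/F_0(\zeta_t))$ is a subgroup of $\PSL_2(\F_t)^2$ with surjective projections. So it is isomorphic to $\PSL_2(\F_t)$ or to its square, and it is generated by elements of order $t$. As $t>[M:\Q]$, we get $L\cap M\subset F_0(\zeta_t)$. As $t$ is unramified in $M$, we get $L\cap M=F_0$.

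Hence there is a place $v_1\notin T$, prime to $2t_1$, that splits completely in $M$ and whose Frobenius in $\Gal(L/F_0)$ is a complex conjugation. Then $q_{v_1}\equiv-1\bmod t_1$ and $a_{v_1}(\pi)\equiv a_{v_1}(\pi')\equiv0$. Lemma \ref{Raise} gives forms $\pi_1$ and $\pi_1'$ that contain the same type $\Theta_{v_1}$.

The two residual images still contain $\SL_2(\F_t)$ after restriction to $G_F$, because $t>[F:F_0]$. By Corollary \ref{Lift}, $\pi_1'$ ascends, and $\pi$ ascends if $\pi_1$ does. Neither new form has complex multiplication.

Repeat the construction with $\pi_1$ and $\pi_1'$, to get $t_2$, $v_2$, $\pi_2$ and $\pi_2'$. Arrange that $t_1$, $t_2$ and the residue characteristics of $v_1$ and $v_2$ are four distinct odd primes. Now $\pi_2$ and $\pi'_2$ lie in the set $\cA$ of Section 4, and $\pi'_2$ ascends. It suffices to show that $\pi_2$ ascends.

\emph{Step 3: crossing a congruence.} By Proposition \ref{Connected}, it is enough to prove the following: if $\tau,\tau'\in\cA$ are congruent modulo $\lambda$ and $\tau'$ ascends, then $\tau$ ascends. Let $\ell$ be the residue characteristic of $\lambda$, choose $\iota:\overline{\Q}_\ell\cong\C$ inducing $\lambda$, and let $\rbar$ be the common residual representation. Choose $i$ with $\ell\ne t_i$ and $v_i\nmid\ell$. By (iii), $\rbar$ is irreducible on the decomposition group at $v_i$. This place splits completely in $M$, so $\rbar|_{G_M}$ is irreducible.

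Suppose that $\ell$ is odd. If $[F(\zeta_\ell):F]=2$, then $\ell\le2[F:\Q]+1$, and so $F(\zeta_\ell)\subset M$. Thus $\rbar|_{G_F}$ satisfies (4) of Theorem \ref{Main} in all cases. It is automorphic because $\tau'$ ascends. So $\tau$ ascends by Corollary \ref{Lift}.

Suppose that $\ell=2$. By Dickson's theorem, the projective image of $\rbar$ is dihedral or is a simple group $\SL_2(\F_{2^s})$. In the first case $\rbar$ is induced from a quadratic extension of $F_0$. This extension is unramified at $v_1$ and $v_2$, where inertia has image of odd order. So it lies in $M$, which is impossible. In the second case the group is generated by its elements of order $t_i>[F:F_0]$. So $G_F$ has the same projective image, and this image is insoluble.

The forms $\tau$ and $\tau'$ are unramified at each $v|2$, and $a_v(\tau)\equiv a_v(\tau')\bmod\lambda$ there by our definition of congruence. So $r_\iota(\tau)$ and $r_\iota(\tau')$ are crystalline above $2$ and ordinary at the same places. This remains true over $F$, and Theorem \ref{Known}(b) shows that $\tau$ ascends.
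\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
We show here that $\rho$ is automorphic. The assertion about $F'$ then follows from Theorem \ref{BC}, whose proof uses only this first assertion.

If $\rhobar$ has soluble image, it is automorphic and Corollary \ref{Lift} applies. Otherwise $\rhobar$ and $\rbar$ have insoluble image, and this persists over soluble extensions. After twisting $\rho$ by a character of finite order, we may assume that $\rhobar=\rbar|_{G_F}$.

By Lemma \ref{Sol} there is a soluble totally real extension $F_1/F_0$ over which $\rbar$ arises from a representation $\pi$ of weight $2$ that is unramified away from $p$. The central character of $\pi$ is totally even and of finite order. Enlarging $F_1$, we may assume that it is trivial and that $F_1$ has even degree. The form $\pi$ has no complex multiplication, since its residual image is insoluble. It is unramified above $2$, since $p$ is odd.

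By Proposition \ref{Ascend}, $\pi$ ascends to $FF_1$. So $\rhobar|_{G_{FF_1}}$ is automorphic, and $\rho|_{G_{FF_1}}$ is automorphic by Corollary \ref{Lift}. The extension $FF_1/F$ is soluble, so $\rho$ is automorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BC}]
It suffices to treat one pair $(p,\iota)$. If $\pi$ is induced from a Hecke character of a CM extension $K_0/F_0$, compose that character with the norm from $K_0F$ and induce to $F$.

Otherwise choose $p>\max(5,[F:F_0])$ so large that $r_\iota(\pi)$ is Fontaine--Laffaille above $p$, and that its reduction $\rbar$ has image containing a conjugate of $\SL_2(\F_p)$ \cite[Proposition 3.8]{Dim}. The image of $G_F$ then contains the same subgroup. Apply the first assertion of Theorem \ref{Main} to the restriction to $G_F$ of an automorphic lift of $\rbar$ of weight $2$. It shows that $\rbar|_{G_F}$ is automorphic.

Fontaine--Laffaille representations are potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}, and this property survives restriction. So $r_\iota(\pi)|_{G_F}$ is automorphic by Theorem \ref{Known}(c).
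\end{proof}

\section{Application to Elliptic Curves}

We use two known results. An elliptic curve over a totally real field $F$ is modular if its $7$-torsion is absolutely irreducible over $F(\zeta_7)$ \cite[Theorem 4]{FLHS}. Every elliptic curve over a totally real field of degree at most $3$ is modular \cite{BCDT,FLHS,DNS}.

\begin{proof}[Proof of Theorem \ref{Ell}]
The representation $\rho$ on $H^1(\cE_{\overline F},\overline{\Q}_p)$ satisfies (1)--(3) of Theorem \ref{Main}.

In case (1) take $p=7$. The representation $\cE[7]$ is irreducible and odd, hence absolutely irreducible. If it stays absolutely irreducible over $F(\zeta_7)$, the first result above applies. Otherwise Theorem \ref{Dihedral} applies, since $[F(\zeta_7):F]=6$.

In case (2) the curve $\cE_0$ is modular. So hypothesis (5) holds, and Theorem \ref{Main} applies.

In case (3) we may assume that $\cE$ has no complex multiplication. It is then a quadratic twist of a curve defined over $\Q(j(\cE))$. That curve is modular, and it remains modular over $F$ by Theorem \ref{BC}.
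\end{proof}

\end{document}
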